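\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\eps{\varepsilon}
\def\LL{\mathbf{L}}
\def\hi{\mathrm{hi}}
\def\lo{\mathrm{lo}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\title[Stable self-similar collapse in high dimensions]{Stable self-similar collapse for the focusing nonlinear Schr\"odinger equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Collapse in the mass-supercritical equation $iu_t+\Delta u+|u|^{p-1}u=0$ on $\RR^d$ is conjectured to be governed by a stable self-similar solution. Stability has been known only for $p$ very close to $1+\frac4d$. We prove the existence of a stable self-similar solution for every odd $p\ge3$, in particular for the cubic equation, in all sufficiently high dimensions. No symmetry is imposed on the perturbations, and the solution attracts an open set of smooth data of finite mass and energy. Up to an error $O(1/d)$ its profile is a multiple of $(|y|^2/d+\Omega)^{-(1+i\Omega)/(p-1)}$, and a matching condition determines $\Omega=\sqrt{p/(p+2)}+O(1/d)$. The proof uses a closed form quasi-solution, a contraction argument, and energy bounds for the Green's function of the linearized problem which do not depend on the dimension. It is not computer-assisted.
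\end{abstract}

\maketitle

\section{Introduction and main results}

A nonlinear equation $F(v)=0$ without explicit solutions may still have a simple quasi-solution, that is, an explicit function $U$ for which $F(U)$ is very small. The error $E=v-U$ satisfies
\[
F'(U)E=-F(U)-N(E)
\]
with $N$ of quadratic order, and a bound on $F'(U)^{-1}$ turns this into a contraction. This strategy was developed in \cite{CHS,CHT}. In their work on the Blasius similarity solution, Costin and Tanveer \cite{CT} showed that the Green's function of $F'(U)$ need not be computed, since an energy inequality bounds it well enough. The parameters left free in $U$ are fixed at the end by a finite dimensional matching condition.

Here we use this scheme for the similarity solutions of
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|^{p-1}u=0,\qquad x\in\RR^d,\quad p>1+\tfrac4d .
\end{equation}
For a real parameter $\Omega$ let
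\[
\alpha=\frac2{p-1},\qquad \gamma=\frac\alpha2(1+i\Omega),\qquad K=1+\Omega^2,\qquad S=2\gamma+y\cdot\nabla .
\]
With $a(t)=\sqrt{2(T-t)}$ and $\tau=\log(a(0)/a(t))$, the substitution $u=a^{-2\gamma}v(\tau,x/a)$ turns \eqref{NLS} into
\begin{equation}\label{flow}
v_\tau=F_\Omega(v):=i\Delta v-Sv+i|v|^{p-1}v .
\end{equation}
Self-similar blow-up solutions correspond to zeros of $F_\Omega$. A conjecture going back to Zakharov \cite{Zak} asserts that there is such a solution which is \emph{stable}, so that it describes the collapse for an open set of data; see \cite{SS,DF,DS}. The numerical evidence covers radial data \cite{MPSS}, nonradial data \cite{LPSSW}, and energy-supercritical powers \cite{YRZ}.

Proofs of stability have been confined to $0<p-1-\frac4d\ll1$, where the profile is close to the ground state. In that regime Merle, Rapha\"el and Szeftel \cite{MRS} obtained an open set of data blowing up at the self-similar rate for $d\le5$. Bahri, Martel and Rapha\"el \cite{BMR} constructed the profiles, and Z.~Li proved their asymptotic stability in low dimensions, see \cite{Li2}.

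Away from that regime, profiles have been constructed with computer assistance, notably for $d=p=3$ \cite{DS,DF,DL}. Energy-subcritical profiles are stable up to finite codimension \cite{Li1}, but this leaves the unstable spectrum undetermined. The energy-supercritical constructions in \cite{RS,MRR,XLi} are not self-similar. For the \emph{defocusing} equation see \cite{MRRS,BCGS} and the preprint \cite{OAI}, which gives stable self-similar blow-up on $\mathbb T^{12}$ for a large odd power. We know of no earlier proof of stable self-similar collapse for the focusing cubic equation in any dimension, or for any energy-supercritical case of \eqref{NLS}.

\subsection{The approximate profile and the main theorem}
Throughout, $p\ge3$ is a fixed odd integer, so that $0<\alpha\le1$. For $\Omega>0$ let
\begin{equation}\label{q}
\eps=\frac4d,\qquad s=\frac{|y|^2}{d},\qquad z=\frac1{s+\Omega},\qquad q=q_\Omega=(\alpha K)^{\alpha/2}z^{\gamma},
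\end{equation}
and let
\[
\Omega_*=\sqrt{\frac p{p+2}} .
\]
We write $q_*,\gamma_*,K_*$ for the values at $\Omega_*$. Errors are measured in the space $X^k$ of functions $v(y)=\int e^{i\xi\cdot y}\hat v(\xi)\,d\xi$ with
\[
\|v\|_k=\int_{\RR^d}(1+|\xi|)^k|\hat v(\xi)|\,d\xi<\infty .
\]
In every dimension $\|v\|_{L^\infty}\le\|v\|_k$ and $\|vw\|_k\le\|v\|_k\|w\|_k$, and $e^{it\Delta}$ is an isometry of $X^k$. Hence \eqref{NLS} is locally well posed in $X^k$.

\begin{Theorem}\label{Thm}
There are $k$, $d_0$ and $C$, depending only on $p$, such that the following holds for every $d\ge d_0$.
\begin{enumerate}
\item[(i)] There are $\Omega$ and a smooth radial solution $Q\neq0$ of $F_\Omega(Q)=0$ with
\[
|\Omega-\Omega_*|+\|Q-q_*\|_k\le C/d .
\]
\item[(ii)] There are $\delta,\kappa,C_d>0$, depending also on $d$, with the following property. If $\eta:=\|u_0-Q\|_k<\delta$, then there are $T$, $x_0$, $\theta$ with $|T-\frac12|+|x_0|+|\theta|\le C_d\eta$ such that the solution of \eqref{NLS} with data $u_0$ exists on $[0,T)$ and
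\[
u(t,x)=\frac{e^{i\theta}}{a(t)^{2\gamma}}\,\big[Q+w(t)\big]\Big(\frac{x-x_0}{a(t)}\Big),\qquad \|w(t)\|_k\le C_d\,\eta\,a(t)^{\kappa}.
\]
\item[(iii)] For every $n>k+\frac d2$, the data in $H^n(\RR^d)$ to which {\rm(ii)} applies form a nonempty open set, which contains functions in $C_c^\infty$. The corresponding solutions stay in $H^n$ on $[0,T)$ and blow up at $T$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The theorem settles the conjecture for odd powers in high dimensions. The number $d_0$ comes from a compactness argument and is not explicit, and we prove nothing about $d=3$.
\end{Remark}

\begin{Remark}
Functions of the form \eqref{q} describe, in a logarithmically corrected variable, blow-up for the Ginzburg--Landau equation \cite{MZ}. Our use of large $d$ rests on Schoenberg's observation \cite{Sch} that radial Fourier transforms become Laplace transforms as $d\to\infty$. The splitting of the linearized operator into a dissipative and a compact part at high regularity follows \cite{MRRS}. The argument of \S\ref{Snl} is the standard one for self-similar solutions, as in \cite{Don}.
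\end{Remark}

We deduce Theorem \ref{Thm} from four propositions. The integer $k$ is fixed in \S\ref{Senergy}. Let
\begin{equation}\label{g0}
e=iqz^2,\qquad g_0(\Omega)=\frac{\Omega\,\big((p+2)\Omega^2-p\big)}{(p-1)^2}.
\end{equation}

\begin{Proposition}\label{P1}
There are polynomials $w_1(z)$, $w_2(z)$, $r(z,\eps)$ and a real number $g_1$, independent of $d$ and smooth in $\Omega>0$, such that $U=q\,(1+\eps w_1+\eps^2w_2)$ satisfies
\begin{equation}\label{resid}
F_\Omega(U)=(\eps g_0+\eps^2g_1)\,e+\eps^3qz\,r(z,\eps).
\end{equation}
\end{Proposition}

\begin{Proposition}\label{P2}
For large $d$ there are $\Omega=\Omega_*+O(\eps)$ and a radial solution $Q$ of $F_\Omega(Q)=0$ such that $\|Q-U\|_{k+2}=O(\eps^3)$ and $\eps g_0+\eps^2g_1=O(\eps^3)$.
\end{Proposition}

The operator $L=F_\Omega'(Q)$ is real linear. Spectral statements always refer to the complexification.

\begin{Proposition}\label{P3}
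For large $d$, the spectrum of $L$ on $X^k$ in $\re\lambda\ge-\alpha/2$ consists of five eigenvalues. Three of them are $2$, $1$ and $0$. They are semisimple, with eigenspaces spanned by $SQ$, by $\partial_1Q,\dots,\partial_dQ$, and by $iQ$. The other two are
\begin{equation}\label{small}
\lambda_0=-\frac{c_p+o(1)}{d},\qquad \lambda_2=-\frac{16|1+\gamma_*|^2/K_*+o(1)}{d^2},
\end{equation}
where $c_p>0$. If $\Pi$ is the Riesz projection for $\{0,1,2\}$, then for some $\kappa>0$
\begin{equation}\label{decay}
\|e^{\tau L}(I-\Pi)\|\le C_de^{-2\kappa\tau},\qquad \|e^{-\tau L}\Pi\|\le C_d\qquad(\tau\ge0).
\end{equation}
\end{Proposition}

\begin{Proposition}\label{P4}
For large $d$, the profile of Proposition \ref{P2} has property {\rm(ii)} of Theorem \ref{Thm}.
\end{Proposition}

The eigenvalue $\lambda_2$ governs the return of an ellipsoidal collapse to a spherical one. For the cubic equation $\Omega_*^2=3/5$ and $\lambda_2\sim-24/d^2$.

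\medskip\noindent{\bf Proof of Theorem \ref{Thm}.}
Part (i) follows from Proposition \ref{P2}, from the bound $\|U-q_*\|_k=O(\eps)$ given by Lemma \ref{LJ} below, and from elliptic regularity. Part (ii) is Proposition \ref{P4}. For (iii), $H^n$ embeds continuously in $X^k$, the space $C_c^\infty$ is dense in $X^k$, and $H^n$ regularity persists as long as the solution is bounded. By (ii), $a(t)^\alpha\|u(t)\|_{L^\infty}\to\|Q\|_{L^\infty}$ as $t\to T$. \qed

\medskip
The propositions are proved in \S\ref{Squasi}, \S\ref{Smatch}, \S\ref{Sspec} and \S\ref{Snl}. The linear theory is in \S\ref{Sgreen} and \S\ref{Slimit}. Constants in $O(\cdot)$ are independent of $d$, except in \S\ref{Snl}.

\section{The quasi-solution and proof of Proposition \ref{P1}}\label{Squasi}

On functions of $s$ we have $\Delta=2\partial_s+\eps s\partial_s^2$ and $y\cdot\nabla=2s\partial_s$. Also
\[
q_s=-\gamma zq,\qquad |q|^{p-1}=\alpha Kz,\qquad (1+is)z=(1-i\Omega)z+i .
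\]
It follows that
\begin{equation}\label{FW}
\frac{F_\Omega(qW)}{q}=2i(1+is)W_s+i\alpha Kz\,(|W|^{p-1}-1)W+i\eps s\,\frac{(qW)_{ss}}q .
\end{equation}
In particular $q$ solves the equation with $\eps=0$, for every $\Omega$. If $W$ is a polynomial in $z$, then \eqref{FW} is a polynomial in $z$ without constant term.

\subsection{The linearization at $\eps=0$}
The linearization of \eqref{FW} at $W=1$, $\eps=0$ is
\[
\mathcal Lw=2i(1+is)w_s+iKz(w+\bar w).
\]
For real $j$ and $c\in\CC$,
\begin{equation}\label{mono}
\mathcal L(cz^j)=2jc\,z^j+(M_jc)\,z^{j+1},\qquad M_jc=iK(c+\bar c)-2ij(1-i\Omega)c .
\end{equation}
As a real linear map of $\CC$, $M_j$ has determinant
\begin{equation}\label{det}
|K-2j(1-i\Omega)|^2-K^2=4Kj(j-1).
\end{equation}
In the two singular cases,
\begin{equation}\label{M1}
M_0c=2iK\re c,\qquad M_1\big((1+i\Omega)c\big)=2K(1-i\Omega)\im c .
\end{equation}

\begin{Lemma}\label{Ldec}
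Every polynomial $r(z)$ without constant term can be written as $r=\mathcal Lw+g\,iz^2$ with $w$ a polynomial and $g\in\RR$. Both can be chosen real linear in $r$ and smooth in $\Omega$. If $r=c_1z+c_2z^2$, then $g=\im((1+i\Omega)c_2)$.
\end{Lemma}
\begin{proof}
By \eqref{mono} and \eqref{det}, the terms of degree at least $3$ can be removed one at a time, starting with the highest. By \eqref{M1} the range of $M_1$ is $(1-i\Omega)\RR$, and it contains $c_2-i\im((1+i\Omega)c_2)$. This leaves $g\,iz^2$ and a multiple of $z$. Finally, $\mathcal L(1)=2iKz$ and $\mathcal L((1+i\Omega)z)=2(1+i\Omega)z$ span $\CC z$ over $\RR$.
\end{proof}

\subsection{End of proof of Proposition \ref{P1}}
Put $W=1+\eps w_1+\eps^2w_2$ in \eqref{FW}. The coefficients of $\eps$ and $\eps^2$ are $\mathcal Lw_1+r_1$ and $\mathcal Lw_2+r_2$, where
\[
r_1=is\,q_{ss}/q=i\gamma(\gamma+1)(z-\Omega z^2)
\]
and $r_2$ is determined by $w_1$. By Lemma \ref{Ldec} we can choose $w_1$, and then $w_2$, so that these coefficients are real multiples of $iz^2$. The first multiple is
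\begin{equation}\label{g0b}
-\frac{\alpha\Omega}2\re\big[(1+i\Omega)^2(1+\gamma)\big]
=-\frac{\Omega}{p-1}\Big[1-\Omega^2+\frac{1-3\Omega^2}{p-1}\Big]=g_0(\Omega),
\end{equation}
and we call the second one $g_1$. This gives \eqref{resid}. \qed

\section{Green's function estimates, uniform in the dimension}\label{Sgreen}

In this section $d\to\infty$, $\Omega=\Omega_d\to\Omega_*$, and $v_d$ is any sequence of radial functions with $\|v_d-q_*\|_k\to0$. We study
\[
F'_\Omega(v_d)=A+B,\qquad A=i\Delta-S,\qquad Bv=iV_1v+iV_2\bar v,
\]
where $V_1=\frac{p+1}2|v_d|^{p-1}$ and $V_2=\frac{p-1}2|v_d|^{p-3}v_d^2$. In the complexification, $\bar v$ becomes an independent unknown $v^*$ obeying the conjugate equation, and pairs $(v,v^*)$ carry the sum norm.

On the Fourier side, $e^{\tau A}$ moves the mass of $\hat v$ from $\xi$ to $e^{-\tau}\xi$ and multiplies it by a factor of modulus $e^{-\alpha\tau}$. A nonzero solution of $Av=0$ would have $|\hat v|$ homogeneous of degree $\alpha-d$, which is not integrable. Hence the domain of $A$ consists of all $v\in X^k$ with $Av\in X^k$ in the sense of distributions.

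\subsection{Angular sectors and their limits}
Let $Y^k=L^1((0,\infty),(1+\sqrt{2\rho})^kd\rho)$, where $\rho$ stands for $|\xi|^2/2$. Let $H$ be a real homogeneous harmonic polynomial of degree $\ell$, and let $d\vartheta$ be the uniform probability measure on the sphere. We say that
\[
v(y)=(-i)^\ell\int_0^\infty m(\rho)\int_{S^{d-1}}e^{i\sqrt{2\rho}\,\vartheta\cdot y}H(\vartheta)\,d\vartheta\,d\rho
\]
lies in sector $\ell$ and has \emph{density} $m$. The density of $\bar v$ is $\bar m$. For $H=1$ this identifies $Y^k$ isometrically with the radial functions in $X^k$. On densities,
\[
Am=-2i\rho m-2\gamma m+2(\rho m)' ,
\]
whatever $d$ and $\ell$ are. Multiplication by a radial function with density $\nu$ preserves each sector. It acts on densities by an operator $T^\nu_{d,\ell}$ of norm at most $\|\nu\|_{Y^k}$, given by \eqref{T} in the Appendix. We write $L_{d,\ell}=A+B_{d,\ell}$ for the operator that $A+B$ induces on densities in sector $\ell$. Thus all the $L_{d,\ell}$ act on the same space $Y^k$.

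The next two lemmas are proved in the Appendix.

\begin{Lemma}\label{LJ}
Fix $\ell$. Let $m\in Y^k$ and
\begin{equation}\label{lap}
f(s)=\int_0^\infty e^{-\rho s}\rho^{\ell/2}m(\rho)\,d\rho .
\end{equation}
Then $(\sqrt2/d)^\ell H(y)f(|y|^2/d)$ has density $J_{d,\ell}m$, where the operators $J_{d,\ell}$ are uniformly bounded on $Y^k$ and tend strongly to $I$ as $d\to\infty$.
\end{Lemma}

We have $z^\beta=\Gamma(\beta)^{-1}\int_0^\infty e^{-\rho s}\rho^{\beta-1}e^{-\Omega\rho}d\rho$. So the lemma applies, for every $k$, to $z^\beta$ and $z^\beta\log z$ when $\re\beta>\ell/2$, and $m$ depends smoothly on $(\beta,\Omega)$. This covers $qz^j$ and $qz^j\log z$ for $j\ge0$ in sector $0$, and for $j\ge1$ in sectors $1$ and $2$. For finite combinations of these functions, bounds and limits for the coefficients therefore give the same bounds and limits in $Y^k$.

In particular, the densities of $V_1,V_2$ converge in $Y^k$ to functions $\nu_1,\nu_2$ that lie in every $Y^{k'}$. The Laplace transforms of $\nu_1,\nu_2$ are the potentials of $q_*$.

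\begin{Lemma}\label{LT}
Let $T^\nu_{\infty,\ell}m=\rho^{-\ell/2}\,\big(\nu*(\rho^{\ell/2}m)\big)$, and let $\mathbf 1$ be the indicator function of a bounded interval. Then $T^\nu_{\infty,\ell}\mathbf 1$ is compact on $Y^k$. Let $\nu_d\to\nu$ in $Y^k$. For fixed $\ell$, $T^{\nu_d}_{d,\ell}\mathbf 1\to T^\nu_{\infty,\ell}\mathbf 1$ in norm. If both $d$ and $\ell$ tend to infinity, then $T^{\nu_d}_{d,\ell}\mathbf 1\to0$ in norm.
\end{Lemma}

We define $L_{\infty,\ell}=A+B_{\infty,\ell}$ using $\Omega_*$, $T^{\nu_1}_{\infty,\ell}$ and $T^{\nu_2}_{\infty,\ell}$. By Lemma \ref{LT}, $B_{d,\ell}\to B_{\infty,\ell}$ strongly.

\subsection{The energy bound}\label{Senergy}
Let $M=1+\|\nu_1\|_{L^1}+\|\nu_2\|_{L^1}$ and fix an integer $k\ge2M$. Everything in this section holds equally for any larger $k$. For $R\ge1$ split $B$ according to the frequency of its argument:
\[
B^\hi=B\,\mathbf 1_{|\xi|>R},\qquad B^\lo=B\,\mathbf 1_{|\xi|\le R}.
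\]

\begin{Lemma}\label{Lenergy}
For all large $R$ and $d$,
\begin{equation}\label{energy}
\|e^{\tau(A+B^\hi)}\|\le e^{-\alpha\tau}\qquad(\tau\ge0).
\end{equation}
This holds on $X^k$, and on $Y^k$ for every $\ell$, including the case $d=\infty$.
\end{Lemma}
\begin{proof}
For $|\xi|>R$, convexity gives
\[
\frac{(1+|\xi+\xi'|)^k}{(1+|\xi|)^k}\le\Big(1+\frac{|\xi'|}R\Big)^k\le1+\frac{(1+|\xi'|)^k}R .
\]
Hence, for large $R$ and $d$,
\[
\|B^\hi v\|_k\le\sum_{j=1}^2\big(\|V_j\|_0+R^{-1}\|V_j\|_k\big)\,\|\mathbf 1_{|\xi|>R}v\|_k\le M\|\mathbf 1_{|\xi|>R}v\|_k .
\]
The norm is an $L^1$ norm. Therefore $D=B^\hi-M\mathbf 1_{|\xi|>R}$ satisfies $\|I+\tau D\|\le1$ for $0\le\tau\le1/M$, and $e^{\tau D}$ is a contraction.

Along $\tau\mapsto e^{-\tau}\xi$, the logarithm of the weight decreases at the rate $k|\xi|/(1+|\xi|)$, which is at least $M$ while $|\xi|>R$. So $A+\alpha+M\mathbf 1_{|\xi|>R}$ also generates a contraction semigroup. Trotter's product formula gives \eqref{energy}. The proof in the sectors is the same, because the angular factors in \eqref{T} and in $T^\nu_{\infty,\ell}$ have modulus at most one.
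\end{proof}

\subsection{Convergence of the Green's functions}

\begin{Lemma}\label{Lconv}
\begin{enumerate}
\item[(a)] Fix $\ell$. The spectrum of $L_{\infty,\ell}$ in $\re\lambda\ge-\alpha/2$ is a finite set of eigenvalues of finite multiplicity. Take small discs around them. For large $d$, the spectrum of $L_{d,\ell}$ in this half-plane lies in the discs. For each disc the Riesz projections $P_d$ converge strongly to $P_\infty$, and have the same rank for large $d$.
\item[(b)] If $d$ and $\ell$ are both large, $L_{d,\ell}$ has no spectrum in $\re\lambda\ge-\alpha/2$.
\item[(c)] Let $Z_d\to Z$ in norm, where $Z$ has finite rank and $L_{\infty,0}+Z$ is injective. Then $(L_{d,0}+Z_d)^{-1}$ exists and is uniformly bounded for large $d$.
\item[(d)] If $\re\lambda\ge-\alpha/2$, $m\in Y^k$, and $(L_{\infty,\ell}-\lambda)m$ lies in every $Y^{k'}$, then so does $m$.
\end{enumerate}
\end{Lemma}
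\begin{proof}
On the half-plane $\re\lambda\ge-3\alpha/4$ let $G_d(\lambda)=(\lambda-A-B^\hi_{d,\ell})^{-1}$ and $\mathcal K_d(\lambda)=G_d(\lambda)B^\lo_{d,\ell}$. By \eqref{energy}, $\|G_d\|\le4/\alpha$. Moreover
\begin{equation}\label{factor}
\lambda-L_{d,\ell}=G_d(\lambda)^{-1}\big(I-\mathcal K_d(\lambda)\big).
\end{equation}
Part (b) follows from the last statement of Lemma \ref{LT}.

Now fix $\ell$. By Duhamel's formula the semigroups in \eqref{energy} converge strongly as $d\to\infty$. Taking Laplace transforms, $G_d\to G_\infty$ strongly, uniformly in $\lambda$. Also $G_\infty(\lambda)\to0$ strongly as $|\lambda|\to\infty$. The operators $B^\lo_{d,\ell}$ converge in norm to a compact operator. It follows that $\mathcal K_d\to\mathcal K_\infty$ in norm, uniformly in $\lambda$, and that $\|\mathcal K_\infty(\lambda)\|\to0$ as $|\lambda|\to\infty$. Together with \eqref{factor} and the analytic Fredholm theorem, this proves (a), except for the ranks.

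Strong convergence gives $\operatorname{rank}P_d\ge\operatorname{rank}P_\infty$ for large $d$. If the inequality were strict along a subsequence, there would be unit vectors $m_d=P_dm_d$ with $P_\infty m_d=0$. Since $G_d$ is holomorphic,
\[
m_d=\frac1{2\pi i}\oint\mathcal K_d(I-\mathcal K_d)^{-1}G_dm_d\,d\lambda .
\]
The first factor converges in norm to a continuous family of compact operators. So a subsequence of $m_d$ converges to a unit vector $m$. Then $m=P_\infty m=0$, which is absurd.

For (c), add $Z_d$ to $B^\lo_{d,0}$ and use \eqref{factor} at $\lambda=0$. For (d), choose $R$ so that \eqref{energy} holds with $d=\infty$ for both $k$ and $k'$. In the identity
\[
m=G_\infty\big(B^\lo_{\infty,\ell}m-(L_{\infty,\ell}-\lambda)m\big),
\]
the bracket lies in $Y^{k'}$, and $G_\infty$ preserves $Y^{k'}$.
\end{proof}

\section{Spectrum of the limiting operator}\label{Slimit}

In this section $\Omega=\Omega_*$. We identify a density $m$ with its transform \eqref{lap}. Then $L_{\infty,\ell}$ becomes $\LL-\ell$, where
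\[
\LL(qw)=q\,\mathcal Lw .
\]
Call a function of $s$ \emph{regular} if it is holomorphic in $\re s>0$ and $C^\infty$ in $\re s\ge0$. By Lemma \ref{Lconv}(d), all generalized eigenfunctions with $\re\lambda\ge-\alpha/2$ are regular. Let
\[
f=(1+i\Omega)qz,\qquad h=\partial_\Omega q=q\Big(\frac{\alpha\Omega}K+\frac{i\alpha}2\log z-\gamma z\Big).
\]
From \eqref{mono}, its derivative in $j$, and \eqref{M1},
\begin{gather}
\LL(iq)=0,\qquad \LL h=\alpha\,iq,\label{id0}\\
(\LL-2)f=0,\qquad(\LL-2)(if)=2K(1-i\Omega)qz^2,\qquad(\LL-2)(f\log z)=2f-2Ke.\label{id2}
\end{gather}

\subsection{Regular solutions are polynomials}
Let $q^*=(\alpha K)^{\alpha/2}z^{\bar\gamma}$.

\begin{Lemma}\label{Lpoly}
Let $\mu,c,c^*\in\CC$. Suppose that the pair $z^{\mu/2}(qW,q^*W^*)$ is regular and is mapped by $\LL-\mu$ to $z^{\mu/2+1}(cq,c^*q^*)$. Then $W$ and $W^*$ are polynomials in $z$.
\end{Lemma}
\begin{proof}
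In the variable $z$ the equations are
\begin{align*}
2\big((1-i\Omega)z+i\big)W_z&=K(W+W^*)-\mu(1-i\Omega)W+ic,\\
2\big((1+i\Omega)z-i\big)W^*_z&=K(W+W^*)-\mu(1+i\Omega)W^*-ic^*.
\end{align*}
The only finite singular points are $z_\pm=(\Omega\pm i)^{-1}$, where the coefficients have simple poles. They correspond to $s=\pm i$, so they lie on the boundary of the disc onto which $z$ maps $\re s>0$.

The solution is smooth up to $z_\pm$, and its Taylor series there solves the system formally. At a simple pole, formal power series solutions converge \cite[Ch.~4, Theorem 3.1]{CL}. The difference between the solution and the sum of the series solves the homogeneous system and vanishes to infinite order at $z_\pm$. By Gronwall's inequality it is zero.

Thus $(W,W^*)$ is holomorphic on a simply connected domain containing both singular points, and so it extends to an entire function. The coefficients are $O(1/|z|)$ at infinity, so its growth is polynomial.
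\end{proof}

\subsection{A functional that annihilates the range}
Let $\zeta=\Omega-Kz$. Then $(1+s^2)\partial_s=(1+\zeta^2)\partial_\zeta$. The segment $\zeta\in[-i,i]$ corresponds to a bounded arc in $\re s\ge0$ joining $-i$ to $i$. For a regular pair $v=(qw,q^*w^*)$ define
\[
\varphi=\frac{(1-is)w-(1+is)w^*}{2i},\qquad
\Phi(v)=\int_\RR\varphi_{\zeta\zeta}(i\tanh t)\,\sech^3t\;e^{i\Omega t}\,dt .
\]

\begin{Lemma}\label{LPhi}
We have $\Phi(\LL v)=0$ for regular $v$. Moreover $\Phi(e)>0$ and $\Phi(h)<0$.
\end{Lemma}
\begin{proof}
Let $v=(qw,q^*w^*)$ and $\sigma=w+w^*$, and let primes denote $\zeta$-derivatives. The function $\varphi$ belonging to $\LL v$ is
\[
(1+s^2)\sigma_s+Kz\sigma=(1+\zeta^2)\sigma'+(\Omega-\zeta)\sigma .
\]
Its second derivative is $(1+\zeta^2)\sigma'''+(3\zeta+\Omega)\sigma''$. So the integrand of $\Phi(\LL v)$ is the $t$-derivative of $-i\sigma''(i\tanh t)\sech^3t\,e^{i\Omega t}$, and the integral vanishes.

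For $e$ we have $\varphi=z^2=(\Omega-\zeta)^2/K^2$. For $h$, up to an affine function of $\zeta$,
\[
\varphi=-\frac{\alpha\Omega}{\Omega-\zeta}+\frac\alpha2\log(\Omega-\zeta).
\]
Therefore $\Phi(e)=2I_0/K^2$ and $\Phi(h)=-2\alpha\Omega I_3-\frac\alpha2I_2$, where
\begin{equation}\label{Ij}
I_j=\int_\RR(\Omega-i\tanh t)^{-j}\sech^3t\;e^{i\Omega t}\,dt .
\end{equation}
In \S\ref{SI} we show that $I_j>0$ for $0\le j\le3$.
\end{proof}

\begin{Lemma}\label{Llimit}
The eigenvalues of $L_{\infty,\ell}$ in $\re\lambda\ge-\alpha/2$ are the following.
\begin{enumerate}
\item[(a)] For $\ell=0,1,2$, the algebraically simple eigenvalue $2-\ell$, with eigenfunction $f$.
\item[(b)] For $\ell=0$, in addition, the eigenvalue $0$. The kernel is spanned by $iq$, and the generalized kernel by $iq$ and $h$.
\end{enumerate}
There are none for $\ell\ge3$.
\end{Lemma}
\begin{proof}
Let $\mu=\lambda+\ell$, so that $\re\mu\ge\ell-\frac12$. By Lemma \ref{Lpoly}, an eigenfunction is given by a pair of polynomials, say of degree $N$. Formulas \eqref{mono} and \eqref{det} extend to pairs and to complex $j$. They show that $M_{\mu/2+N}$ annihilates the leading coefficient, whence $\mu/2+N\in\{0,1\}$. Thus either $\mu=2$, $N=0$ and $\ell\le2$, or $\mu=0$, $N\le1$ and $\ell=0$. As these values are real, we may return to real eigenfunctions.

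Let $\mu=2$. By \eqref{M1} the eigenfunction is a multiple of $f$. If $f$ were in the range of $\LL-2$ on regular functions, then by \eqref{id2} so would be $e$. By Lemma \ref{Lpoly} and \eqref{det}, a preimage of $e$ would have the form $cqz$ with $M_1c=i$. This contradicts \eqref{M1}.

Let $\mu=0$ and $w=c_0+c_1z$. Then $M_1c_1=0$ and $2c_1+M_0c_0=0$. So $c_1$ lies in both $(1+i\Omega)\RR$ and $i\RR$, which forces $c_1=0$ and $c_0\in i\RR$. The Jordan chain \eqref{id0} cannot be prolonged, because $\Phi(iq)=0$ and $\Phi(h)\ne0$.
\end{proof}

\section{Matching and proof of Proposition \ref{P2}}\label{Smatch}

We work with radial functions in $X^{k+2}$, and with $|\Omega-\Omega_*|\le\sqrt\eps$. Let $\psi(v)=\im(v(0)/q_*(0))$. Since $v(0)=\int m\,d\rho$, this is a bounded functional on densities which does not depend on $d$. Consider
\[
\tilde Lv=F'_\Omega(U)v+\psi(v)e .
\]
The limiting operator $\LL+\psi(\cdot)e$ is injective. Indeed, an element $v$ of its kernel is regular by Lemma \ref{Lconv}(d). Applying $\Phi$ gives $\psi(v)=0$. Hence $v$ is a multiple of $iq$, and $v=0$ since $\psi(iq)=1$. Lemma \ref{Lconv}(c) applies along every sequence $\Omega_d\to\Omega_*$. So $\|\tilde L^{-1}\|\le C$ for large $d$, uniformly in $\Omega$.

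Let $N(E)=F_\Omega(U+E)-F_\Omega(U)-F'_\Omega(U)E$. On the unit ball, the algebra property gives
\[
\|N(E)-N(\tilde E)\|\le C(\|E\|+\|\tilde E\|)\|E-\tilde E\|,
\]
with $C$ independent of $d$. By Lemma \ref{LJ}, $\|qzr\|\le C$. Therefore the equation
\[
E=-\tilde L^{-1}\big(\eps^3qzr+N(E)\big)
\]
is contractive in a ball of radius $O(\eps^3)$. Its solution depends continuously on $\Omega$, and by \eqref{resid}
\[
F_\Omega(U+E)=\big(\eps g_0+\eps^2g_1-\psi(E)\big)\,e .
\]
It remains to make the real coefficient on the right vanish. It equals $\eps(g_0(\Omega)+O(\eps))$, and by \eqref{g0}
\begin{equation}\label{gprime}
g_0(\Omega_*)=0,\qquad g_0'(\Omega_*)>0 .
\end{equation}
So the coefficient has opposite signs at $\Omega_*\pm\sqrt\eps$ and vanishes in between. At a zero we have $\Omega=\Omega_*+O(\eps)$ and $\eps g_0+\eps^2g_1=\psi(E)=O(\eps^3)$. Take $Q=U+E$. \qed

\section{The small eigenvalues and proof of Proposition \ref{P3}}\label{Sspec}

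From now on $\Omega$ and $Q$ are as in Proposition \ref{P2}, and we apply \S\ref{Sgreen} with $v_d=Q$. The symmetries of \eqref{NLS} give, for any smooth $v$,
\begin{equation}\label{sym}
\begin{gathered}
F'(v)\,iv=iF(v),\qquad (F'(v)-1)\,\partial_jv=\partial_jF(v),\\
(F'(v)-2)\,Sv=(S+2)F(v),
\end{gathered}
\end{equation}
where $F=F_\Omega$. The functions $iQ$, $\partial_jQ$ and $SQ=i\Delta Q+i|Q|^{p-1}Q$ are nonzero and lie in $X^k$. So they are eigenfunctions of $L$ with eigenvalues $0$, $1$ and $2$.

By Lemmas \ref{Lconv} and \ref{Llimit}, for large $d$ the operators $L_{d,\ell}$, $\ell\ge0$, have altogether five eigenvalues in $\re\lambda\ge-\alpha/2$, counted with multiplicity. We have just found three. The remaining ones, $\lambda_0$ in sector $0$ and $\lambda_2$ in sector $2$, are real and tend to zero. To compute them we use that $L-F'(U)$ has norm $O(\eps^3)$ in every sector.

\subsection{The radial eigenvalue}
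Let $P_d$ be the Riesz projection of $L_{d,0}$ near $0$, and let $h_d=\partial_\Omega U$. Differentiate \eqref{resid} in $\Omega$. Since $\partial_\Omega F_\Omega(v)=-i\alpha v$ and $g_0(\Omega)=O(\eps)$,
\begin{equation}\label{Lh}
Lh_d=\alpha\,iQ+\eps g_0'(\Omega)\,e+O(\eps^2).
\end{equation}
The densities of $iQ$ and $P_dh_d$ converge to those of $iq_*$ and $h$. So they form a basis of the range of $P_d$. Write $P_de=b_d'\,iQ+b_dP_dh_d$. Applying $P_d$ to \eqref{Lh} shows that $L$ is triangular in this basis, with diagonal entries $0$ and
\[
\lambda_0=\eps g_0'(\Omega)\,b_d+O(\eps^2).
\]
Here $b_d\to b$, where $P_\infty e=b'\,iq_*+bh$. Both $e-P_\infty e$ and $iq_*$ are images of regular functions under $\LL$. By Lemma \ref{LPhi}, $b=\Phi(e)/\Phi(h)<0$. With \eqref{gprime}, this gives the first formula in \eqref{small}, with $c_p=-4b\,g_0'(\Omega_*)>0$.

\subsection{The eigenvalue in sector $2$}
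This eigenvalue vanishes to first order in $\eps$. We reach the second order by extrapolating from the symmetry modes in sectors $0$ and $1$.

Let $\mathcal D$ be the differential expression $F'(U)-2$ acting on functions of $s$. For $H$ harmonic of degree $\ell$,
\[
F'(U)\big(H\phi(s)\big)=H\,(\mathcal D+2-\ell+i\ell\eps\,\partial_s)\phi .
\]
Let
\[
f_0=\frac{SU}{\alpha\Omega},\qquad f_1=-\frac2\alpha U_s .
\]
Since $Sq=2\gamma\Omega zq$ and $q_s=-\gamma zq$, both have the form $qz\,(1+i\Omega+O(\eps))$, where the bracket is a polynomial in $z$ and $\eps$. By Proposition \ref{P2}, $F(U)=O(\eps^3)$. Here and in the next two displays, $O(\eps^3)$ denotes $qz$ times a polynomial in $z$ of bounded degree with coefficients $O(\eps^3)$. By \eqref{sym},
\begin{equation}\label{f01}
\mathcal Df_0=O(\eps^3),\qquad(\mathcal D+i\eps\partial_s)f_1=O(\eps^3).
\end{equation}
Put $f_2=2f_1-f_0$ and $\phi_d=(f_1-f_0)/\eps$. Then
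\begin{equation}\label{f2}
(\mathcal D+2i\eps\partial_s)f_2=2\eps^2\,i\partial_s\phi_d+O(\eps^3).
\end{equation}
The operator on the left is $F'(U)$ in sector $2$. As $d\to\infty$, $f_2$ tends to $f$, and $\phi_d$ tends to a function $\phi$ which is $q_*z$ times a polynomial. Pass to densities by Lemma \ref{LJ}, and apply the rank one Riesz projection of $L_{d,2}$ to \eqref{f2}. With $P$ the limiting projection, we obtain
\begin{equation}\label{lam2}
\Big(\lim_{d\to\infty}\eps^{-2}\lambda_2\Big)f=2P(i\phi_s).
\end{equation}

We evaluate the right side at $\Omega=\Omega_*$. By \eqref{g0b}, $(1+i\Omega)^2(1+\gamma)=i\beta$ with $\beta$ real, and $|\beta|=K|1+\gamma|$. Hence
\[
f_s=-(1+\gamma)(1+i\Omega)qz^2=-\frac{i\beta}K(1-i\Omega)qz^2 .
\]
The projection $P$ annihilates the range of $\LL-2$. So \eqref{id2} gives $P((1-i\Omega)qz^2)=0$ and $Pe=f/K$. In other words, $P(cqz^2)=K^{-1}\im((1+i\Omega)c)\,f$ for $c\in\CC$. In particular
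\[
P(if_s)=0,\qquad P(f_s)=-\frac\beta K f .
\]
Subtracting the equations \eqref{f01}, dividing by $\eps$ and passing to the limit, we find
\[
(\LL-2)\phi=-if_s=-\frac\beta K(1-i\Omega)qz^2 .
\]
By \eqref{id2} and Lemma \ref{Llimit}, $\phi=-\frac{\beta}{2K^2}\,if+cf$ with $c$ real. Therefore
\[
2P(i\phi_s)=\frac\beta{K^2}P(f_s)=-\frac{\beta^2}{K^3}f=-\frac{|1+\gamma|^2}Kf .
\]
With \eqref{lam2}, this is the second formula in \eqref{small}.

\subsection{End of proof of Proposition \ref{P3}}
Fix a large $d$. The operator $B^\lo$ is compact on $X^k$, because the translates $\hat V_j(\cdot-\xi)$, $|\xi|\le R$, form a compact subset of the weighted $L^1$ space.

We use the following fact \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}. Suppose that a generator is a compact perturbation of the generator of a semigroup of size $O(e^{-\alpha\tau})$, and let $\alpha'<\alpha$. Then its spectrum in $\re\lambda\ge-\alpha'$ consists of finitely many eigenvalues of finite multiplicity, and on the kernel of their Riesz projection its semigroup is $O(e^{-\alpha'\tau})$. By Lemma \ref{Lenergy} this applies to $L$.

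Since $Q$ is radial, $L$ commutes with the projections onto spherical harmonics. The components of a generalized eigenfunction of $L$ are therefore generalized eigenfunctions of the $L_{d,\ell}$, and they determine it. So the eigenvalues found above are all the eigenvalues of $L$ in $\re\lambda\ge-\alpha/2$, and the generalized eigenspaces for $0,1,2$ are as stated. Since $\lambda_0,\lambda_2<0$, the bounds \eqref{decay} hold for $0<2\kappa<\min(|\lambda_0|,|\lambda_2|)$. \qed

\section{Control of the error in time and proof of Proposition \ref{P4}}\label{Snl}

Here $d$ is fixed, and norms are those of $X^k$. For $v=Q+w$, equation \eqref{flow} reads $w_\tau=Lw+N(w)$, where $N$ satisfies the quadratic estimate of \S\ref{Smatch}. For small $w_0$ consider
\begin{multline*}
w(\tau)=e^{\tau L}(I-\Pi)w_0+\int_0^\tau e^{(\tau-\tau')L}(I-\Pi)N(w(\tau'))\,d\tau'\\
-\int_\tau^\infty e^{(\tau-\tau')L}\,\Pi N(w(\tau'))\,d\tau' .
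\end{multline*}
By \eqref{decay}, this equation is contractive in the ball $\sup_\tau e^{\kappa\tau}\|w(\tau)\|\le C_d\|w_0\|$ of continuous functions. Its solution depends continuously on $w_0$. It is a mild solution of $w_\tau=Lw+N(w)$ with initial value $w_0-\mathcal C(w_0)$, where
\[
\mathcal C(w_0)=\Pi w_0+\int_0^\infty e^{-\tau L}\,\Pi N(w(\tau))\,d\tau=\Pi w_0+O(\|w_0\|^2).
\]

We remove $\mathcal C$ by matching the symmetry parameters. For $\mathbf b=(b,x_0,\theta)\in\RR^{d+2}$ let
\[
w_0^{\mathbf b}(y)=e^{-i\theta}e^{2\gamma b}u_0(x_0+e^by)-Q(y).
\]
Translations and dilations are strongly continuous on $X^k$, and $SQ,\nabla Q\in X^k$. Hence $w_0^{\mathbf b}$ is continuous in $\mathbf b$, and
\[
w_0^{\mathbf b}=b\,SQ+x_0\cdot\nabla Q-\theta\,iQ+o(|\mathbf b|)+O(\eta).
\]
Identify the range of $\Pi$ with $\RR^{d+2}$ by the basis $SQ,\partial_jQ,-iQ$. Then $\mathcal C(w_0^{\mathbf b})=\mathbf b+o(|\mathbf b|)+O(\eta)$. For small $\eta$, the continuous map $\mathbf b\mapsto\mathbf b-\mathcal C(w_0^{\mathbf b})$ sends a ball of radius $C_d\eta$ into itself. By Brouwer's theorem, $\mathcal C(w_0^{\mathbf b})=0$ for some $\mathbf b$ in this ball.

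For this $\mathbf b$ put $T=e^{2b}/2$. The function $e^{i\theta}a^{-2\gamma}(Q+w)(\tau,(x-x_0)/a)$ solves \eqref{NLS} on $[0,T)$ and equals $u_0$ at $t=0$. By uniqueness it is $u$. Since $e^{-\tau}=e^{-b}a(t)$, the bound in (ii) follows. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{LJ}}
Let $\xi$ be a centered Gaussian vector with covariance $(2t/d)I$. Then $|\xi|^2/2=t\chi$, where $d\chi$ is chi-squared with $d$ degrees of freedom, and the direction of $\xi$ is uniform and independent of $\chi$. Since $H$ is harmonic, Hecke's identity gives
\[
H(y)e^{-t|y|^2/d}=\Big(\frac{d}{2t}\Big)^\ell(-i)^\ell\,\EE\big[H(\xi)e^{i\xi\cdot y}\big].
\]
Multiplying by $(\sqrt2/d)^\ell t^{\ell/2}m(t)$ and integrating in $t$, we get
\[
(J_{d,\ell}m)(\rho)=\EE\big[\chi^{\ell/2-1}m(\rho/\chi)\big].
\]
As $d\to\infty$, $\chi\to1$ in probability and all its positive moments stay bounded. The lemma follows, because dilations are strongly continuous on $Y^k$. \qed

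\subsection{Proof of Lemma \ref{LT}}
Let $|\xi|^2=2\rho$, and let $\xi'$ be uniformly distributed on the sphere $|\xi'|^2=2t$. Let $\mathsf z$ be the cosine of the angle between $\xi$ and $\xi'$. The number $\rho'=|\xi+\xi'|^2/2$ and the cosine $c$ of the angle between $\xi$ and $\xi+\xi'$ are
\[
\rho'=\rho+t+2\sqrt{\rho t}\,\mathsf z,\qquad c=\frac{\sqrt\rho+\sqrt t\,\mathsf z}{\sqrt{\rho'}} .
\]
By the Funk--Hecke formula \cite[Ch.~2]{AH}, for bounded test functions $\phi$,
\begin{equation}\label{T}
\int\phi\;T^\nu_{d,\ell}m\,d\rho=\iint\EE\big[\phi(\rho')\,C_{d,\ell}(c)\big]\,\nu(t)\,m(\rho)\,dt\,d\rho .
\end{equation}
Here $C_{d,\ell}$ is the Gegenbauer polynomial normalized by $C_{d,\ell}(1)=1$. Laplace's formula \cite[Ch.~2]{AH} states that
\[
C_{d,\ell}(c)=\EE\big(c+i\sqrt{1-c^2}\,\mathsf z'\big)^\ell,
\]
where $\mathsf z'$ is a coordinate of a uniform point of $S^{d-2}$. Both $\mathsf z$ and $\mathsf z'$ tend to $0$ in probability. Thus $|C_{d,\ell}|\le1$, and $C_{d,\ell}(c)\to c^\ell$ uniformly for fixed $\ell$. If $d,\ell\to\infty$, then $C_{d,\ell}\to0$ locally uniformly in $(-1,1)$.

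All the operators in the lemma have norm at most $\|\nu\|_{Y^k}$. So we may assume that $\nu_d=\nu\in C_c(0,\infty)$. The domain is an $L^1$ space, so it suffices to compare the kernels in $Y^k$, uniformly for $\rho$ in a bounded interval.

For any fixed $\delta'>0$, the event $|\mathsf z|>\delta'$ contributes $o(1)$. Let $|\mathsf z|\le\delta'$ with $\delta'$ small. On the support of $\nu$, the map $t\mapsto\rho'$ is then $C^1$-close to $t\mapsto\rho+t$. Also $c$ is close to $\sqrt{\rho/(\rho+t)}$, which is bounded away from $1$. Changing variables from $t$ to $\rho'$, we see that for fixed $\ell$ the kernel converges to
\[
\nu(\rho'-\rho)\,(\rho/\rho')^{\ell/2},
\]
and that it converges to $0$ if $\ell\to\infty$. The displayed function is the kernel of $T^\nu_{\infty,\ell}$. As an element of $Y^k$ it depends continuously on $\rho\ge0$, which gives compactness. \qed

\subsection{Positivity of the integrals \eqref{Ij}}\label{SI}
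Let $\Omega=\cot t_0$ with $0<t_0<\pi/2$. Then $\Omega\cosh t-i\sinh t=\sqrt K\cosh(t-it_0)$, and so
\[
I_j=K^{-j/2}\int_\RR\sech^j(t-it_0)\,\sech^{3-j}t\;e^{i\Omega t}\,dt .
\]
For $0\le t_1<\pi/2$ we have
\[
\int_\RR\sech(t-it_1)\,e^{i\omega t}dt=\pi e^{-\omega t_1}\sech(\pi\omega/2),
\]
which is a positive Schwartz function of $\omega$. Hence $I_j$ is a positive multiple of a convolution of three positive functions, evaluated at $\Omega$.

\end{document}
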